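\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{ex}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\poly}{poly}

\title{Approximating Dirichlet eigenvalues of general convex bodies\\ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Dirichlet eigenvalues of $-\Delta+V$ on a body $K\subset\R^n$ describe the tones of a drum and the energy levels of a quantum system. Grid methods compute them at a cost exponential in $n$. For convex $K$ and $V$, the known polynomial-time algorithms are quantum, and they cover only the lowest eigenvalue or special instances. We give a classical randomized algorithm that approximates the first $k$ eigenvalues for arbitrary convex $K$ and $V$. Its running time is polynomial in the dimension, the inverse accuracy and the size of $V$, multiplied by $k^{O(\log\log k)}$. In particular, every fixed Dirichlet eigenvalue of a convex body has a fully polynomial randomized approximation scheme. The analysis rests on a new heat trace inequality that holds uniformly over convex bodies and convex potentials.
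\end{abstract}

\section{Introduction}

The low eigenvalues of the Dirichlet Laplacian govern the vibration of membranes, the escape of diffusions and the energy of confined particles. Their computation is a basic task of numerical analysis. In many-particle problems the dimension $n$ is large, so the dependence of the cost on $n$ is decisive. For the volume of a convex body, randomization is known to reduce this dependence to a polynomial~\cite{DFK}.

Much less is known for eigenvalues. Finite differences and finite elements produce matrices of exponential size. For smooth bounded potentials on a cube, every deterministic algorithm has exponential cost~\cite{Pap}, and the power of classical randomized algorithms has been raised as an open question~\cite{PT,HP}. Positive results have come from quantum computation. Papageorgiou and Petras~\cite{PP} approximate the lowest eigenvalue for convex potentials on a cube. Hadfield and Papageorgiou~\cite{HP} approximate a constant number of energy levels on a cube when the potential is smooth and bounded by a constant. Lee~\cite{Lee} approximates the lowest eigenvalue for a class of smooth convex potentials on $\R^n$, and obtains the first polynomial-time algorithm, again quantum, for the lowest frequency of a convex polytope. These works leave two questions. Is a quantum computer needed for convex instances? Can any efficient algorithm reach the second eigenvalue of a general convex body?

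A natural classical approach is to replace numerical integration by sampling. The heat kernel is an integral over paths, and the integrand is log-concave for convex instances~\cite{BL}. This leads fairly directly to the lowest eigenvalue. The higher eigenvalues are harder, because their contribution to the heat operator could be exponentially small at every temperature. We prove that convexity excludes this. As a consequence, a random matrix of heat kernel values reveals the low spectrum, and both questions are settled: every fixed eigenvalue can be approximated in classical polynomial time.

We also apply the result to the fundamental gap, to convex potentials on the whole space, and to the counting of eigenvalues.

\section{Eigenvalue estimator}

Section~\ref{sec:background} fixes the setting and Section~\ref{sec:problem} explains the obstacle. The algorithm and its guarantee are given in Section~\ref{sec:proposal}, and Section~\ref{sec:discussion} compares them with earlier work.

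\subsection{Background: Dirichlet eigenvalues and log-concave measures}
\label{sec:background}

Let $B_r$ be the centered Euclidean ball of radius $r$. Let $K\subset\R^n$ be a convex body and $V$ a convex function on $K$, with
\begin{equation}
B_1\subset K\subset B_R,\qquad 0\le V\le\Lambda .
\label{eq:input}
\end{equation}
They are given by a membership oracle and an evaluation oracle. Time counts oracle calls and arithmetic operations. The operator $H=-\Delta+V$ is defined by the form
\[
\cE(f)=\int(|\nabla f|^2+V|f|^2)\,\diff x,\qquad f\in H_0^1(\operatorname{int}K).
\]
Its eigenvalues, counted with multiplicity, are $\lambda_1<\lambda_2\le\cdots$, with real orthonormal eigenfunctions $\psi_j$. Its heat trace is $Z(t)=\sum_je^{-t\lambda_j}$. Comparison with a cube of side $2/\sqrt n$, and with the free heat kernel, gives
\begin{equation}
\lambda_k\le\bar\lambda:=\Lambda+3n^2k^2,\qquad e^{-t\bar\lambda}\le Z(t)\le(R/\sqrt t)^n .
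\label{eq:apriori}
\end{equation}
The letters $c,C$ denote positive universal constants. We use four known results.
\begin{enumerate}[{(F}1)]
\item The kernel of $e^{-tH}$ is log-concave on $K\times K$~\cite[Section 6]{BL}.
\item Suppose that a convex body $B_1\subset\mathcal C\subset B_{R'}$ in $\R^d$ and a convex function $U:\mathcal C\to[0,R']$ are given by oracles. In time $\poly(d,1/\gamma,\log R',\log(1/\delta))$ one can estimate $\int_{\mathcal C}e^{-U}$ to relative error $\gamma$ with probability $1-\delta$. In the same time one can sample from the density proportional to $e^{-U}$ within total variation distance $\gamma$. See~\cite{DFK,LV}; a near-minimizer of $U$ to start from is supplied by the ellipsoid method~\cite{GLS}.
\item (Kannan--Lov\'asz--Simonovits theorem.) There is a universal $C_P\ge1$ such that
\[
\Var_\nu f\le C_P\|\Cov\nu\|_{\op}\int|\nabla f|^2\diff\nu
\]
for every log-concave probability measure $\nu$ and every locally Lipschitz $f\in L^2(\nu)$. We quote~\cite[Theorem 1.1]{BKL}, which builds on a criterion of Song and Zhang; see also~\cite{BK}.
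\item (Slicing theorem.) The density of a log-concave probability measure $\nu$ on $\R^m$ is at most $C^m(\det\Cov\nu)^{-1/2}$~\cite{KL}.
\end{enumerate}

\subsection{Problem: exponentially small Gibbs weights}
\label{sec:problem}

The trace $Z(t)$ is a log-concave integral over loops, and $-t^{-1}\log Z(t)$ approaches $\lambda_1$ at rate $1/t$. Thus (F2) suffices for $\lambda_1$. For $j\ge2$, sampling gives access to the \emph{Gibbs weight}
\[
w_j(t)=e^{-t\lambda_j}/Z(t),
\]
but only up to an inverse polynomial additive error. We therefore need a time $t$ at which this weight is not too small.

There are two competing requirements. Since $w_j(t)\le e^{-t(\lambda_j-\lambda_1)}$, the product $t(\lambda_j-\lambda_1)$ can be at most logarithmic. By that time, however, the total contribution of the higher eigenvalues must already be under control, and they are exponentially numerous. The bounds \eqref{eq:apriori} lose a factor exponential in $n$ and cannot provide this control.

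\subsection{Proposal: a stochastic approach to the low spectrum}
\label{sec:proposal}

We first explain how to estimate the weights. Fix $t>0$, a small $\eta>0$ and an even integer $m$. Put $\tau=t/m$ and $K'=(1-\eta)K$. Let $\cT$ be the operator on $L^2(K')$ with kernel
\[
\cT(x,y)=(4\pi\tau)^{-n/2}\exp\Big(-\frac{|x-y|^2}{4\tau}-\frac{\tau}{2}\{V(x)+V(y)\}\Big),
\]
and let $q$ be the kernel of $\cT^m$. Draw $x_1,\ldots,x_N$ independently from the density $q(x,x)/\tr\cT^m$, and form the matrix
\begin{equation}
G_{ab}=\frac1N\,\frac{q(x_a,x_b)}{\sqrt{q(x_a,x_a)\,q(x_b,x_b)}} .
\label{eq:gram}
\end{equation}
The sampling, the entries of $G$, and an estimate $\hat Z(t)$ of $\tr\cT^m$ are all provided by (F2). Let $\hat z_j(t)$ be $\hat Z(t)$ times the $j$th largest eigenvalue of the estimated matrix. Each sample point yields an unbiased rank-one estimate of $\cT^m/\tr\cT^m$ of norm one, so the required $N$ does not depend on the dimension.

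\begin{prop}
\label{prop:weights}
Let $t>0$ and $\gamma,\delta\in(0,1)$. With suitable parameters and the median of independent runs, this procedure achieves
\[
|\hat Z(t)-Z(t)|\le\gamma Z(t),\qquad |\hat z_j(t)-e^{-t\lambda_j}|\le\gamma Z(t)\quad(j\le k)
\]
with probability $1-\delta$. Its running time is $\poly(n,k,\Lambda,t,1/t,1/\gamma,\log R,\log(1/\delta))$.
\end{prop}

The proof is in Appendix~\ref{app:weights}. The next inequality removes the obstacle of Section~\ref{sec:problem}. Throughout, write
\[
\ell=\log(8k),\qquad L=\log n+\ell\log\ell\qquad(k\ge2),
\]
and note that $L\ge\ell\ge1$.

\begin{theorem}
\label{thm:trace}
There is a universal $C_*\ge1$ such that, for every convex body $K\subset\R^n$, every bounded convex $V$ and every $k\ge2$,
\[
\sum_{j\ge1}e^{-t(\lambda_j-\lambda_1)}\le e^{C_*\ell}\qquad\text{whenever}\qquad t\ge\frac{C_*L}{\lambda_k-\lambda_1}.
\]
\end{theorem}

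Theorem~\ref{thm:trace} is proved in Appendix~\ref{app:trace}. It involves neither $R$ nor $\Lambda$, and its dependence on the dimension is optimal.

\begin{ex}
Let $K=[-1,1]^n$, $V=0$ and $g=\lambda_2-\lambda_1$. The sum in Theorem~\ref{thm:trace} is at least $(1+e^{-tg})^n$. At $t=(\log n)/(2g)$ it is therefore at least $e^{\sqrt n/2}$.
\end{ex}

The full algorithm is as follows. Given $k\ge2$ and $\eps\in(0,1)$, set
\[
T=C_*L,\qquad \beta=e^{-3T},\qquad \gamma=\frac{\beta\eps}{20\bar\lambda},\qquad t_1=\frac{2(\bar\lambda+n\log R+1)}{\eps}.
\]
\begin{enumerate}
\item Apply Proposition~\ref{prop:weights} at $t_1$ and at every power of two in $[1/\bar\lambda,\,4T/\eps]$.
\item Output $\hat\lambda_1=-t_1^{-1}\log\hat Z(t_1)$.
\item For $2\le j\le k$, look for one of these powers of two with $\hat z_j(t)\ge\beta\hat Z(t)/2$. If there is one, output $\hat\lambda_j=-t^{-1}\log\hat z_j(t)$. Otherwise output $\hat\lambda_j=\hat\lambda_1$.
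\end{enumerate}

\begin{theorem}
\label{thm:main}
Under \eqref{eq:input}, with probability at least $1-\delta$ the output satisfies $|\hat\lambda_j-\lambda_j|\le\eps$ for all $j\le k$. The running time is
\[
\poly\big(n,\Lambda,1/\eps,\log R,\log(1/\delta)\big)\cdot k^{O(\log\log 8k)},
\]
where the degree of the polynomial does not depend on $k$.
\end{theorem}

\begin{proof}
The running time follows from $1/\beta=n^{O(1)}k^{O(\log\log8k)}$. Divide the failure probability among the calls, and suppose that they all succeed. By \eqref{eq:apriori},
\[
e^{-t_1\lambda_1}\le Z(t_1)\le e^{-(t_1-1)\lambda_1}R^n,
\]
so $|\hat\lambda_1-\lambda_1|\le\eps/2$.

Suppose that a time $t$ passes the test for $j$. Then $\hat z_j(t)\ge\beta Z(t)/3$, and hence $|e^{-t\lambda_j}/\hat z_j(t)-1|\le3\gamma/\beta$. It follows that $|\hat\lambda_j-\lambda_j|\le6\gamma/(\beta t)\le\eps$.

If $\lambda_j-\lambda_1\ge\eps/2$, one of the powers of two satisfies $T\le t(\lambda_j-\lambda_1)\le2T$. Theorem~\ref{thm:trace}, applied with $j$ in place of $k$, gives $w_j(t)\ge e^{-2T-C_*\ell}\ge\beta$, and this $t$ passes the test. So if no time passes, then $\lambda_j-\lambda_1<\eps/2$, and $\hat\lambda_1$ is within $\eps$ of $\lambda_j$.
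\end{proof}

\subsection{Discussion: a comparison with existing approaches}
\label{sec:discussion}

\begin{enumerate}[(i)]
\item \textbf{Model of computation.} The algorithms of~\cite{PP,Lee} are quantum. Theorem~\ref{thm:main} and Section~\ref{sec:application} show that ground energy estimation for convex potentials and convex drums offers no superpolynomial quantum speedup at inverse polynomial accuracy.
\item \textbf{Excited states.} The works~\cite{PP,Lee} treat only $\lambda_1$. The method of~\cite{HP} allows nonconvex potentials, but it needs a bounded perturbation of an operator with known eigenfunctions. We need no such reference operator and no separation between eigenvalues, and we count multiplicities.
\item \textbf{Input.} For a polytope, the cost in~\cite{Lee} is polynomial in $R$ and in the number of facets. Ours is polynomial in $\log R$ and uses only membership queries. No smoothness is assumed.
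\item \textbf{Sampled kernel matrices.} Diagonalizing a matrix of transition amplitudes between random points is the Monte Carlo Hamiltonian method of~\cite{HKLM}. The convergence of such matrices is studied in~\cite{KG}. What is new here is Theorem~\ref{thm:trace}, which turns the method into an algorithm with a worst-case guarantee in high dimension.
\item \textbf{Limitations.} We do not obtain a polynomial dependence on $k$. The factor $k^{O(\log\log8k)}$ is polynomial in $n$ for $k\le n^{O(1/\log\log n)}$, and slightly superpolynomial beyond that. The exponents have not been optimized, and we make no claim of practical efficiency.
\end{enumerate}

\section{Application to drums, gaps and potentials on the whole space}
\label{sec:application}

\paragraph{Convex drums.} Let $V=0$ and $B_r\subset K\subset B_R$. In polynomial time one finds an ellipsoid inside $K$ whose dilate by $2n^2$ about its center contains $K$~\cite[Chapter 4]{GLS}. Translate and rescale so that this ellipsoid is centered and its shortest semiaxis is $1$. Then $K$ contains $B_1$ and lies in a slab of width $4n^2$, so $\lambda_1\ge\pi^2/(16n^4)$. Theorem~\ref{thm:main} therefore gives $\lambda_1,\ldots,\lambda_k$ to \emph{relative} error $\eps$ in time
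\[
\poly\big(n,1/\eps,\log(R/r),\log(1/\delta)\big)\cdot k^{O(\log\log8k)} .
\]
For each fixed $k$ this is a fully polynomial randomized approximation scheme.

\paragraph{The fundamental gap.} Andrews and Clutterbuck~\cite{AC} proved that $\lambda_2-\lambda_1\ge3\pi^2/\operatorname{diam}(K)^2$. Under \eqref{eq:input}, the gap can thus be computed to relative error $\eps$ in time $\poly(n,R,\Lambda,1/\eps,\log(1/\delta))$. Theorem~\ref{thm:trace} with $k=2$ also gives the counting bound
\[
\#\{j:\lambda_j\le\lambda_1+s(\lambda_2-\lambda_1)\}\le(2n)^{Cs}\qquad(s\ge1).
\]

\paragraph{The whole space.} Let $V\ge0$ be convex on $\R^n$, with $V\le\Lambda$ on $B_1$ and $V(x)\ge\Lambda+1$ for $|x|\ge R$. Then Theorem~\ref{thm:main} also holds for $-\Delta+V$ on $\R^n$.

To see this, set $\eta=c\eps/\bar\lambda$, $b=\bar\lambda/\eta^4$ and $K=\{V\le b\}$. Convexity gives $B_1\subset K\subset B_{bR}$. Restriction to $K$ can only raise the eigenvalues. Conversely, let $f$ be a unit vector in the span of the first $j\le k$ eigenfunctions on $\R^n$. Then $\int_{K^c}f^2\le\eta^4$. The gauge of $K$ is $1$-Lipschitz, so there is a cutoff $0\le\chi\le1$ that equals $1$ on $K$, vanishes outside $(1+\eta)K$, and has $|\nabla\chi|\le1/\eta$. Hence
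\[
\|\chi f\|^2\ge1-\eta^4,\qquad \|\nabla(\chi f)\|\le\|\nabla f\|+\eta .
\]
Convexity also gives $V(y/(1+\eta))\le V(y)+\eta\Lambda$. By the min--max principle, the trial functions $(\chi f)((1+\eta)x)$ show that restriction to $K$ raises $\lambda_j$ by $O(\eta\bar\lambda)\le\eps/2$.

\section{Conclusion}

We gave a classical randomized algorithm for the low Dirichlet spectrum of a general convex body with a convex potential. It runs in polynomial time for every fixed number of eigenvalues. Its correctness follows from a heat trace inequality in which the dimension appears only through $\log n$. It remains open whether $\ell\log\ell$ can be replaced by $\ell$ in that inequality, which would make the same algorithm polynomial in $k$.

\appendix

\section{Proof of Proposition~\ref{prop:weights}}
\label{app:weights}

It suffices to obtain errors $O(\gamma)Z(t)$ with probability $3/4$, for small $\gamma$. Let $\mu_1\ge\mu_2\ge\cdots\ge0$ be the eigenvalues of $\cT$.

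\paragraph{Discretization.} By \eqref{eq:apriori}, there is a polynomially bounded $M\ge\Lambda+1$ with
\begin{equation}
\sum_{\lambda_j>M}e^{-t\lambda_j}\le e^{-tM/2}Z(t/2)\le\gamma Z(t).
\label{eq:tail}
\end{equation}
Let $\lambda_j\le M$, and let $f$ be a unit vector in the span of $\psi_i(\cdot/(1-\eta))$, $i\le j$. It is supported in $K'$. Since $V((1-\eta)y)\le V(y)+\eta\Lambda$, we have $\cE(f)\le\lambda_j+O(\eta M)$. For $g=e^{\tau V/2}f$ and small $\tau M$,
\[
\langle g,\cT g\rangle=\langle f,e^{\tau\Delta}f\rangle\ge1-\tau\int|\nabla f|^2,\qquad \|g\|^2\le1+\tau\int Vf^2+\tau^2\Lambda^2,
\]
where $e^{\tau\Delta}$ is the free heat operator. The min--max principle gives $\mu_j\ge1-\tau\lambda_j-O(\tau\eta M+\tau^2M^2)$, so
\begin{equation}
\mu_j^m\ge e^{-t\lambda_j}\exp\{-O(t\eta M+t\tau M^2)\}.
\label{eq:lower}
\end{equation}

For the other direction, write $Z(t)$ as a Feynman--Kac integral over Brownian loops. Given its positions $y_1,\ldots,y_m$ at the multiples of $\tau$, a loop is the polygon through these points plus independent Brownian bridges. With probability at least $1-2nm\,e^{-\eta^4/(n\tau)}$, all the bridges stay within $\eta^2$ of zero.

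If $z\in K'$ and $|w|\le\eta^2$, then $z+w/\eta\in K$. Hence $z+w=(1-\eta)z+\eta(z+w/\eta)$ lies in the interior of $K$, and $V(z+w)\le V(z)+\eta\Lambda$. By convexity, the time integral of $V$ along the polygon is at most $\tau\sum_iV(y_i)$. Keeping only the polygons in $K'$, we obtain
\begin{equation}
Z(t)\ge\big(1-2nm\,e^{-\eta^4/(n\tau)}\big)\,e^{-t\eta\Lambda}\,\tr\cT^m .
\label{eq:upper}
\end{equation}
Choose $1/\eta$, and then $m$, polynomially large, so that the correction factors in \eqref{eq:lower} and \eqref{eq:upper} are at least $1-\gamma$. Together with \eqref{eq:tail}, this gives
\begin{equation}
\sum_j|\mu_j^m-e^{-t\lambda_j}|=\tr\cT^m-Z(t)+2\sum_j(e^{-t\lambda_j}-\mu_j^m)_+=O(\gamma)Z(t).
\label{eq:lone}
\end{equation}

\paragraph{Sampling.} The function $u_x=\cT^{m/2}(x,\cdot)/\sqrt{q(x,x)}$ is a unit vector in $L^2(K')$. We have
\[
\E[u_{x_a}\otimes u_{x_a}]=\cT^m/\tr\cT^m,\qquad G_{ab}=\langle u_{x_a},u_{x_b}\rangle/N .
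\]
Thus $G$ has the same nonzero eigenvalues as $N^{-1}\sum_au_{x_a}\otimes u_{x_a}$. The expected squared Hilbert--Schmidt distance of this operator from its mean is at most $1/N$. Take $N=k+\lceil20/\gamma^2\rceil$. By the inequalities of Markov and Weyl, with probability $0.95$ the $j$th eigenvalue of $G$ is within $\gamma$ of $\mu_j^m/\tr\cT^m$ for all $j\le k$.

The sampling density is a marginal of a log-concave density on $(K')^m$, whose normalizing constant is $\tr\cT^m$. Each $q(x,y)$ is a log-concave integral over $(K')^{m-1}$. The convex exponents lie in $[0,mR^2/\tau+t\Lambda]$, so (F2) applies after rescaling. Sample within total variation distance $1/(20N)$. Estimate all the integrals to relative error $\gamma$, with total failure probability $0.05$. Each entry of $G$ then changes by $O(\gamma/N)$, so each eigenvalue changes by $O(\gamma)$. Now \eqref{eq:lone} completes the proof. \qed

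\section{Proof of Theorem~\ref{thm:trace}}
\label{app:trace}

Write $E=\lambda_k-\lambda_1$. For a probability density $\rho$ on $\R^n$ with covariance eigenvalues $\sigma_i^2$, and for $\kappa>0$, define
\[
m(\kappa)=\#\{i:\kappa\sigma_i^2\ge1\},\qquad D(\kappa)=\sum_i\log_+(\kappa\sigma_i^2).
\]
We will apply these quantities to the position density of the Gibbs state. Low energy forces $D$ to be small (Proposition~\ref{prop:cov}). Small $D$ forces the entropy to be small (Proposition~\ref{prop:entropy}). Small entropy in turn forces low energy, so a continuity argument finishes the proof.

\subsection{Preparation}

\begin{prop}
\label{prop:cov}
There are universal constants $\delta_0>0$ and $a\ge1$ with the following property. If $\rho$ is a log-concave probability density with $\sqrt\rho\in H^1_0(\operatorname{int}K)$ and $\cE(\sqrt\rho)\le\lambda_1+\delta_0E$, then
\begin{equation}
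D(\kappa)\le a\ell\,e^{a\ell\kappa/E}\qquad(0<\kappa\le E/a).
\label{eq:profile}
\end{equation}
\end{prop}

\begin{proof}
The constant $\delta_0\le1/4$ is chosen in Step 3. Fix $\kappa$ with $m=m(\kappa)\ge1$; when $m(\kappa)=0$, the bounds \eqref{eq:det} and \eqref{eq:count} below are trivial. Let $Y(x)\in\R^m$ be $\sqrt\kappa$ times the first $m$ principal components of $x$, and let $\nu$ be the law of $Y$ under $\rho$. Then $\nu$ is log-concave, $\Cov\nu\succeq I$, and $\log\det\Cov\nu=D(\kappa)$.

\emph{Step 1: trial functions.} For $\alpha>0$, define unit vectors and an operator by
\[
u_y=e^{-\alpha|y|^2/2}\bigoplus_{j\ge0}\sqrt{\alpha^j/j!}\;y^{\otimes j},\qquad \cG_\nu=\int u_y\otimes u_y\,\diff\nu(y).
\]
Then $\langle u_y,u_{y'}\rangle=e^{-\alpha|y-y'|^2/2}$. Let $s_k(\nu)$ be the sum of the $k$ largest eigenvalues of $\cG_\nu$. It is convex in $\nu$ and invariant under translations of $\nu$.

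For $\xi\sim N(0,\alpha I_m)$, put $g_\xi=e^{i\xi\cdot Y}\sqrt\rho$, so that $\cE(g_\xi)=\cE(\sqrt\rho)+\kappa|\xi|^2$. If $\alpha\kappa m\le\delta_0E$, then
\[
\E\sum_{j\ge k}|\langle g_\xi,\psi_j\rangle|^2\le\frac{\E\,\cE(g_\xi)-\lambda_1}{E}\le2\delta_0 .
\]
The operator $\E[g_\xi g_\xi^*]$ has kernel $\sqrt{\rho(x)\rho(x')}\langle u_{Y(x)},u_{Y(x')}\rangle$, so it has the same nonzero spectrum as $\cG_\nu$. Therefore
\begin{equation}
\alpha\kappa m\le\delta_0E\quad\Longrightarrow\quad s_k(\nu)\ge1-2\delta_0 .
\label{eq:capture}
\end{equation}

\emph{Step 2: a determinant bound.} Take $\alpha=1$. The Schur test and (F4) give
\[
\|\cG_\nu\|_{\op}\le\sup_y\int e^{-|y-y'|^2/2}\diff\nu(y')\le C^me^{-D(\kappa)/2}.
\]
Since $s_k(\nu)\le k\|\cG_\nu\|_{\op}$, \eqref{eq:capture} yields
\begin{equation}
\kappa\,m(\kappa)\le\delta_0E\quad\Longrightarrow\quad D(\kappa)\le2\ell+Cm(\kappa).
\label{eq:det}
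\end{equation}

\emph{Step 3: a dimension bound.} We show that there is a universal $c_1>0$ such that
\begin{equation}
m(\kappa)\le Cd\,e^{\ell/d}\qquad\text{for every integer }1\le d\le c_1E/\kappa .
\label{eq:count}
\end{equation}
We may assume $m\ge d$. Let $N$ be a standard Gaussian vector in $\R^m$ independent of $Y\sim\nu$, and let $\nu_z$ be the law of $Y$ given $Y+N=z$.

By (F4), the differential entropy of $Y$ is at least $D(\kappa)/2-Cm$. The mutual information between $Y$ and $Y+N$ is at most $\frac12\log\det(I+\Cov\nu)\le D(\kappa)/2+m$. The conditional entropy of $Y$ is thus at least $-Cm$. Since Gaussians maximize entropy at a given variance, $\E\tr\Cov\nu_z\ge c_0m$ for a universal $c_0\in(0,1)$.

Each $\nu_z$ has a log-concave density with respect to the standard Gaussian measure. Harg\'e's inequality~\cite{Har} states that a vector $Y'$ obtained by centering such a law satisfies $\E h(Y')\le\E h(N)$ for every convex $h$. In particular $\tr\Cov\nu_z\le m$, so $\tr\Cov\nu_z\ge c_0m/2$ with probability at least $c_0/2$.

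Set $\alpha=4d/(c_0m)$ and $c_1=c_0\delta_0/4$. Then \eqref{eq:capture} and convexity give $\E[1-s_k(\nu_z)]\le2\delta_0$. We can therefore fix $z$ with
\[
\tr\Cov\nu_z\ge c_0m/2,\qquad 1-s_k(\nu_z)\le4\delta_0/c_0 .
\]
Let $Y',Y''$ be independent, each with the centered version of $\nu_z$ as its law. There is a projection $\Pi$ of rank $k$ with $\E\|(I-\Pi)u_{Y'}\|^2\le4\delta_0/c_0$.

Let $Q$ be the projection onto the tensor degrees $j\ge d$. Then $\|Qu_y\|^2$ is the probability that a Poisson variable of mean $\alpha|y|^2$ is at least $d$. This is at least $1/2$ when $|y|^2\ge c_0m/4$. Since $\E|Y'|^4\le3m^2$, the Paley--Zygmund inequality gives
\[
\E\|Qu_{Y'}\|^2\ge q_0:=c_0^2/96 .
\]
On the other hand, the exponential series gives $|\langle Qu_y,Qu_{y'}\rangle|\le(\alpha|y\cdot y'|)^d/d!$. Two applications of Harg\'e's inequality give $\E(Y'\cdot Y'')^{2d}\le(2d)^d(3m)^d$. Hence $\cG'=\E[Qu_{Y'}\otimes Qu_{Y'}]$ satisfies
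\[
\|\cG'\|_{\HS}^2\le\frac{\alpha^{2d}(6dm)^d}{d!^2}\le\Big(\frac{Cd}{m}\Big)^d .
\]
Splitting $u_{Y'}$ along $\Pi$ and $I-\Pi$, and using $\tr(\Pi\cG')\le\sqrt k\|\cG'\|_{\HS}$, we get
\[
q_0\le\E\langle Qu_{Y'},u_{Y'}\rangle\le\E\|\Pi Qu_{Y'}\|+\E\|(I-\Pi)u_{Y'}\|\le\big(k\|\cG'\|_{\HS}^2\big)^{1/4}+\sqrt{4\delta_0/c_0}.
\]
Choose $\delta_0$ so that the last term equals $q_0/2$. Then $k(Cd/m)^d\ge(q_0/2)^4$, which proves \eqref{eq:count}.

\emph{Step 4: conclusion.} For $\kappa\le c_1E$, take $d=\min\{\lfloor c_1E/\kappa\rfloor,\lceil\ell\rceil\}$ in \eqref{eq:count}. This gives
\[
m(\kappa)\le C\ell\exp\{2\ell\kappa/(c_1E)\}.
\]
For $\kappa_0=cE/\ell$ with $c$ small, \eqref{eq:det} applies and gives $D(\kappa_0)\le C\ell$. Finally,
\[
D(\kappa)\le D(\kappa_0)+m(\kappa)\log_+(\kappa/\kappa_0),
\]
and \eqref{eq:profile} follows.
\end{proof}

Call a density \emph{regular} if it is the convolution of a compactly supported log-concave density with $N(0,\eta I)$, for some $\eta>0$. Such a density equals $e^{-\varphi}$, where $\varphi$ is smooth and convex and its derivatives of each order at least two are bounded.

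The next proposition decomposes a regular density into pieces of small covariance. It uses Eldan's stochastic localization~\cite{Eld}, run only in the directions of large variance. The It\^o calculation follows the pattern of~\cite{Guan}.

\begin{prop}
\label{prop:local}
Let $C_0=e^{8C_P}$, let $\rho$ be regular, and let $\kappa>0$. There is a random probability density $\nu(x)\propto\rho(x)\exp(b\cdot x-x^\top Bx/2)$, with $B\succeq0$, such that
\[
\E\nu=\rho,\qquad \Cov\nu\preceq\frac2\kappa I,\qquad \E\KL(\nu\|\rho)\le D(C_0\kappa),\qquad \E\tr B\le2\kappa D(C_0\kappa).
\]
\end{prop}

\begin{proof}
Let $\rho_r\propto\rho\exp(b_r\cdot x-x^\top B_rx/2)$ have mean $\bar x_r$ and covariance $A_r$. Take a smooth $\chi:\R\to[0,1]$ that vanishes below $1/\kappa$ and equals $1$ above $2/\kappa$, and put $G_r=\chi(A_r)$. Starting from $b_0=0$ and $B_0=0$, solve
\[
\diff b_r=G_r^2\bar x_r\,\diff r+G_r\,\diff W_r,\qquad \diff B_r=G_r^2\,\diff r ,
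\]
where $W$ is a standard Brownian motion. The coefficients are smooth, and regularity implies that $|\bar x_r|$ grows at most linearly in $|b_r|$. The solution therefore exists for all time. It\^o's formula gives $\diff\rho_r(x)=\rho_r(x)(x-\bar x_r)\cdot G_r\diff W_r$. Consequently $\KL(\rho_r\|\rho)$ has drift $\frac12\tr(G_r^2A_r)$, and
\[
\diff A_r=\int(x-\bar x_r)^{\otimes2}\,\{(x-\bar x_r)\cdot G_r\diff W_r\}\,\diff\rho_r(x)-A_rG_r^2A_r\,\diff r .
\]

Take a smooth $g$ that vanishes below $-\log(C_0\kappa)$, has $g'=1$ above $-\log\kappa$, and satisfies $0\le g''\le1/(4C_P)$. Put $f(\alpha)=g(\log\alpha)$, so that $0\le f(\alpha)\le\log_+(C_0\kappa\alpha)$. For $\alpha>\alpha'>0$,
\begin{equation}
\alpha\alpha'\,\frac{f'(\alpha)-f'(\alpha')}{\alpha-\alpha'}\le\frac{\alpha'\{g'(\log\alpha)-g'(\log\alpha')\}}{\alpha-\alpha'}\le\frac1{4C_P}.
\label{eq:divided}
\end{equation}
Let $\alpha_i$ be the eigenvalues of $A_r$. For $X\sim\rho_r$, let $\xi_i$ be the coordinates of $A_r^{-1/2}(X-\bar x_r)$ in an eigenbasis, and put $S_l=\E_{\rho_r}[\xi_l\,\xi\xi^\top]$. By (F3),
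\[
\|S_l\|_{\HS}^4=\big(\E_{\rho_r}[\xi_l\,\xi^\top S_l\xi]\big)^2\le\Var_{\rho_r}(\xi^\top S_l\xi)\le4C_P\|S_l\|_{\HS}^2 ,
\]
so $\|S_l\|_{\HS}^2\le4C_P$. Using \eqref{eq:divided}, the drift of $\tr f(A_r)$ is
\[
-\tr(G_r^2A_r)+\frac12\sum_l\chi(\alpha_l)^2\alpha_l\sum_{i,j}\alpha_i\alpha_j\frac{f'(\alpha_i)-f'(\alpha_j)}{\alpha_i-\alpha_j}(S_l)_{ij}^2\le-\frac12\tr(G_r^2A_r),
\]
where the quotient means $f''(\alpha_i)$ if $\alpha_i=\alpha_j$. Since $f\ge0$, stopping the local martingale and passing to the limit yields
\begin{equation}
\E\int_0^\infty\tr(G_r^2A_r)\,\diff r\le2D(C_0\kappa).
\label{eq:cost}
\end{equation}

Let $\zeta=\inf\{r:\|A_r\|_{\op}\le2/\kappa\}$. Before time $\zeta$ the integrand in \eqref{eq:cost} is at least $2/\kappa$, so $\zeta<\infty$ almost surely. Take $\nu=\rho_\zeta$. The mass that $\rho_r$ gives to any fixed set is a bounded martingale, so $\E\nu=\rho$. The relative entropy bound follows from \eqref{eq:cost} and Fatou's lemma. The last bound follows from \eqref{eq:cost} and $\tr G_r^2\le\kappa\tr(G_r^2A_r)$.
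\end{proof}

For a regular density $\rho=e^{-\varphi}$, let $\Phi_s$ be the stochastic flow of the Langevin equation
\[
\diff X_s=-\nabla\varphi(X_s)\,\diff s+\sqrt2\,\diff W_s .
\]
Let $\cL=\Delta-\nabla\varphi\cdot\nabla$ be its generator, $P_s$ its semigroup, and $h_s(x,y)$ the kernel of $P_s$ with respect to $\rho$. The Jacobian $J_s=\nabla\Phi_s$ solves $J_s'=-\nabla^2\varphi(X_s)J_s$, so $\|J_s\|_{\op}\le1$. The function
\[
\Theta(s)=\E\int\|J_s(x)\|_{\HS}^2\,\diff\rho(x)
\]
is nonincreasing, with $\Theta(0)=n$.

\begin{prop}
\label{prop:langevin}
Let $\rho$ be regular. For all $s,\kappa,t>0$:
\begin{enumerate}[(a)]
\item $\Theta'(s)\le-\dfrac{\kappa}{4C_P}\big\{\Theta(s)-8C_PD(C_0\kappa)\big\}$;
\item $\displaystyle\int\log h_t(x,x)\,\diff\rho(x)\le\log2+D(C_0/t)+9C_P\Theta(t/66)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of (a)]
Let $\nu=e^{-\phi}$ be as in Proposition~\ref{prop:local}, so that $\nabla^2\phi=\nabla^2\varphi+B$. By (F3), its Poincar\'e constant is at most $1/\omega$, where $\omega=\kappa/(2C_P)$. For a bounded smooth vector field $v$ with bounded derivatives, consider the Helffer--Sj\"ostrand form~\cite{HS}
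\[
\mathcal Q_\nu(v)=\int\big(\|\nabla v\|_{\HS}^2+v^\top\nabla^2\phi\,v\big)\diff\nu .
\]
Put $g=v\cdot\nabla\phi-\operatorname{div}v$. Integration by parts gives $\int g\,\diff\nu=0$, $\int v\,\diff\nu=\int xg\,\diff\nu$, and
\[
\int g^2\diff\nu=\int\big(\tr[(\nabla v)^2]+v^\top\nabla^2\phi\,v\big)\diff\nu\le\mathcal Q_\nu(v).
\]
Since $\Cov\nu\preceq I/\omega$, the Cauchy--Schwarz inequality gives $|\int v\,\diff\nu|^2\le\mathcal Q_\nu(v)/\omega$. The Poincar\'e inequality bounds the total variance of $v$ by the same quantity. Hence
\begin{equation}
\mathcal Q_\nu(v)\ge\frac{\kappa}{4C_P}\int|v|^2\diff\nu .
\label{eq:forms}
\end{equation}

On matrix fields, the maps $M\mapsto\E[J_s^\top M(\Phi_s)J_s]$ form a semigroup with generator
\[
M\mapsto\cL M-\nabla^2\varphi\,M-M\,\nabla^2\varphi .
\]
This generator is a bounded symmetric perturbation of $\cL$, so the semigroup is self-adjoint on $L^2(\rho)$. Let $M_s=\E[J_s^\top J_s]$ be the image of the constant field $I$. It is smooth with bounded derivatives, and $0\preceq M_s\preceq I$. Self-adjointness gives
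\[
\Theta(2s)=\int\tr M_{2s}\,\diff\rho=\int\tr M_s^2\,\diff\rho .
\]
Differentiating, we find
\[
-\Theta'(2s)=\int\big\{\|\nabla M_s\|_{\HS}^2+2\tr(M_s\nabla^2\varphi\,M_s)\big\}\diff\rho .
\]
Apply \eqref{eq:forms} to the columns of $M_s$, sum, and average over $\nu$. Since $\E\nu=\rho$ and $\tr(M_sBM_s)\le\tr B$, we obtain
\[
-\Theta'(2s)+\E\tr B\ge\frac{\kappa}{4C_P}\Theta(2s).
\]
The bound on $\E\tr B$ in Proposition~\ref{prop:local} now gives (a).
\end{proof}

\begin{proof}[Proof of (b)]
Put $s=t/66$ and $u=32s$, so that $s+u=t/2$. Wang's Harnack inequality~\cite{Wang} states that, for convex $\varphi$ and bounded $f\ge0$,
\[
(P_uf(x))^2\le P_uf^2(y)\,e^{|x-y|^2/(2u)} .
\]
Apply it at the points $\Phi_s(x)$ and $\Phi_s(y)$, and let $r$ be their distance. The Cauchy--Schwarz inequality gives
\[
(P_{t/2}f(x))^2\le P_{t/2}f^2(y)\;\E e^{r^2/(2u)} .
\]
By convexity of $\varphi$, shifting $W$ by a path of Cameron--Martin norm $z$ moves $\Phi_s(x)$ by at most $\sqrt{2s}\,z$. Gaussian concentration therefore gives $\mathbb P(r\ge\E r+z)\le e^{-z^2/(16s)}$, and so $\E e^{(r-\E r)_+^2/u}\le2$. With $d(x,y)^2=\E r^2$, it follows that $\E e^{r^2/(2u)}\le2e^{d(x,y)^2/u}$.

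Multiply by $e^{-d(x,y)^2/u}$, integrate in $y$, and take the supremum over $\int f^2\diff\rho=1$. Since $h_t(x,x)=\|h_{t/2}(x,\cdot)\|_{L^2(\rho)}^2$, we obtain
\[
\log h_t(x,x)\le\log2-\log\int e^{-d(x,y)^2/u}\diff\rho(y)\le\log2+\KL(\nu\|\rho)+\frac1u\int d(x,y)^2\diff\nu(y)
\]
for every probability density $\nu$. The second step is Jensen's inequality.

Take $\nu$ from Proposition~\ref{prop:local} with $\kappa=1/t$, independently of the flow. Applying (F3) to each coordinate of $\Phi_s$ gives
\[
\iint d(x,y)^2\,\diff\nu(x)\diff\nu(y)\le4C_Pt\int\E\|J_s(x)\|_{\HS}^2\,\diff\nu(x).
\]
Integrate the bound on $\log h_t(x,x)$ against $\nu$ and average over $\nu$. Since $4t/u\le9$, this proves (b).
\end{proof}

A \emph{state} is an operator $\Gamma=\sum_jw_j\,\phi_j\otimes\phi_j$, where the $\phi_j$ are real and orthonormal in $L^2(\R^n)$, the $w_j>0$ sum to one, and the kinetic energy $\sum_jw_j\int|\nabla\phi_j|^2$ is finite. Its position density, entropy and excess kinetic energy are
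\[
\rho=\sum_jw_j\phi_j^2,\qquad S(\Gamma)=-\sum_jw_j\log w_j,\qquad F(\Gamma)=\sum_jw_j\int|\nabla\phi_j|^2-\int|\nabla\sqrt\rho|^2 .
\]
The Cauchy--Schwarz inequality gives $F(\Gamma)\ge0$.

\begin{prop}
\label{prop:entropy}
There is a universal $C_1$ with the following property. If the position density of $\Gamma$ is log-concave, has compact support and satisfies \eqref{eq:profile}, then
\[
S(\Gamma)\le tF(\Gamma)+C_1\ell\qquad\text{for all }t\ge C_1L/E .
\]
\end{prop}

\begin{proof}
\emph{Step 1: smoothing.} Let $\Gamma_\eta$ be the average of the translates of $\Gamma$ by an $N(0,\eta I)$ vector. Its position density $\rho_\eta$ is regular, and its kinetic energy equals that of $\Gamma$. Concavity of the entropy gives $S(\Gamma_\eta)\ge S(\Gamma)$. Since $\sqrt{\rho_\eta}\to\sqrt\rho$ in $L^2$, lower semicontinuity of the Dirichlet integral gives $\limsup_{\eta\to0}F(\Gamma_\eta)\le F(\Gamma)$. For small $\eta$ we also have $\Cov\rho_\eta\preceq2\Cov\rho$. It therefore suffices to treat a state whose density $\rho$ is regular and satisfies
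\begin{equation}
8C_PD(C_0\kappa)\le b\ell\,e^{b\ell\kappa/E}\qquad(0<\kappa\le E/b),
\label{eq:profile2}
\end{equation}
with a universal $b\ge1$.

\emph{Step 2: entropy and the heat kernel.} We adapt the Golden--Thompson argument of Frank and Lieb~\cite{FL}. The functions $f_j=\phi_j/\sqrt\rho$ are orthonormal in $L^2(\rho)$ and satisfy $\sum_jw_jf_j^2=1$. Expanding $\nabla(f_j\sqrt\rho)$ shows that
\[
F(\Gamma)=\sum_jw_j\int|\nabla f_j|^2\diff\rho .
\]
Let $\Omega(x)=\log h_t(x,x)\ge0$. The Golden--Thompson inequality~\cite[Chapter 8]{Sim} gives
\[
\tr e^{t\cL-\Omega}\le\tr\big(e^{-\Omega/2}P_te^{-\Omega/2}\big)=\int e^{-\Omega(x)}h_t(x,x)\,\diff\rho(x)=1 .
\]
Put $e_j=\int(t|\nabla f_j|^2+\Omega f_j^2)\diff\rho$. By Jensen's inequality, $\sum_je^{-e_j}\le\tr e^{t\cL-\Omega}\le1$. Hence
\begin{equation}
S(\Gamma)\le\sum_jw_je_j=tF(\Gamma)+\int\log h_t(x,x)\,\diff\rho(x).
\label{eq:GT}
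\end{equation}

\emph{Step 3: decay of $\Theta$.} Let $y(s)=\log\{\Theta(s)/(2b\ell)\}$, so that $y(0)\le\log n$. While $y\ge1$, choose $\kappa=(E/b)\min\{1,y/\ell\}$. Then \eqref{eq:profile2} gives $8C_PD(C_0\kappa)\le\Theta/2$, and Proposition~\ref{prop:langevin}(a) yields
\[
y'\le-\frac{E}{8C_Pb}\min\{1,y/\ell\}.
\]
Thus $y\le\ell$ after time $8C_Pb(\log n)/E$, and $y\le1$ after a further time $8C_Pb\,\ell(\log\ell)/E$. It follows that $\Theta(s)\le2eb\ell$ for $s\ge8C_PbL/E$.

Let $t\ge528\,C_PbL/E$. Then $\Theta(t/66)\le2eb\ell$, and \eqref{eq:profile2} gives $D(C_0/t)\le eb\ell$. By Proposition~\ref{prop:langevin}(b), the integral in \eqref{eq:GT} is at most $C\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:trace}}

Consider the Gibbs state $\Gamma_t=\sum_jw_j(t)\,\psi_j\otimes\psi_j$, with the $\psi_j$ extended by zero, and put
\[
\bar Z(t)=\sum_je^{-t(\lambda_j-\lambda_1)},\qquad U(t)=\sum_jw_j(t)(\lambda_j-\lambda_1).
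\]
Then $S(\Gamma_t)=tU(t)+\log\bar Z(t)$.

The position density $\rho_t$ is the normalized diagonal of the heat kernel, so it is log-concave by (F1). The functions $(\sum_{j\le N}w_j(t)\psi_j^2)^{1/2}$ are bounded in $H_0^1(\operatorname{int}K)$ and converge in $L^2$ to $\sqrt{\rho_t}$. Hence $\sqrt{\rho_t}\in H_0^1(\operatorname{int}K)$. The potential energy depends only on the position density, so
\begin{equation}
U(t)=F(\Gamma_t)+\{\cE(\sqrt{\rho_t})-\lambda_1\},
\label{eq:split}
\end{equation}
and both terms on the right are nonnegative.

Let $C_*\ge1$ satisfy $C_*\ge4C_1/\delta_0$, and put $t_0=C_*L/E$. Suppose that $t\ge t_0$ and $U(t)\le\delta_0E$. By \eqref{eq:split} and Proposition~\ref{prop:cov}, the density $\rho_t$ satisfies \eqref{eq:profile}. Proposition~\ref{prop:entropy}, applied with time $t/2$, gives $S(\Gamma_t)\le tU(t)/2+C_1\ell$. Equivalently,
\begin{equation}
\frac t2\,U(t)+\log\bar Z(t)\le C_1\ell .
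\label{eq:final}
\end{equation}
Since $\bar Z\ge1$ and $L\ge\ell$, this implies $U(t)\le2C_1\ell/t_0\le\delta_0E/2$.

Thus on $[t_0,\infty)$ the function $U$ takes no value in $(\delta_0E/2,\,\delta_0E]$. It is continuous and tends to zero at infinity, so $U\le\delta_0E/2$ on the whole of $[t_0,\infty)$. Therefore \eqref{eq:final} holds for every $t\ge t_0$, and $\bar Z(t)\le e^{C_*\ell}$. \qed

\end{document}
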